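\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\clip}{\operatorname{clip}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\F}{\mathbb{F}}

\title{Inverters of size $o(n\log n)$\\ with the minimum number of negations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Boolean circuit of size $o(n\log n)$ that negates $n$ bits using only $\lceil\log(n+1)\rceil$ negation gates, the least possible number. More precisely, the size is $O(n\log n\cdot\log\log\log n/\log\log n)$. Hence the $O(n\log n)$ inverter of Beals, Nishino and Tanaka is not optimal. We obtain the same bound for computing all the pseudo-complements on a slice of the Boolean cube by a monotone circuit.
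\end{abstract}

\section{Introduction}

Along an increasing chain in the Boolean cube, a monotone function changes its value at most once. One negation gate can roughly double the number of alternations available to a circuit, and it can do no more. This is the reason behind Markov's theorem~\cite{Mar58}: $\lceil\log(n+1)\rceil$ negations suffice for every function of $n$ variables with any number of outputs, and this many are necessary for the \emph{inverter}
\[(x_1,\ldots,x_n)\mapsto(\neg x_1,\ldots,\neg x_n).\]

The inverter governs the cost of saving negations in general, because the negations of any circuit can be pushed to its inputs by doubling its size. Fischer~\cite{Fis75} gave an inverter of polynomial size with the minimum number of negations. Tanaka and Nishino~\cite{TN94} reduced the size to $O(n\log^2n)$. Beals, Nishino and Tanaka~\cite{BNT98} reduced it to $O(n\log n)$, by running a sorting network forwards and then backwards. This left the following question open.

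\begin{prob}\label{prob:main}
Does an inverter with $\lceil\log(n+1)\rceil$ negations need $\Omega(n\log n)$ gates?
\end{prob}

\paragraph{Contribution of this article.}
The answer is negative. Put
\[\varphi(n)=n\log n\cdot\frac{\log\log\log n}{\log\log n}\]
for $n\geq16$, and $\varphi(n)=1$ for smaller $n$.

\begin{thm}\label{thm:inverter}
The inverter on $n$ bits has a circuit of size $O(\varphi(n))$ with $\lceil\log(n+1)\rceil$ negations.
\end{thm}

If the number of ones in the input is known in advance, then no negation is needed at all. Monotone functions that agree with $\neg x_1,\ldots,\neg x_n$ on such inputs are called \emph{pseudo-complements}. Berkowitz~\cite{Ber82} used them to show that the monotone and general complexities of a slice function are close. Valiant~\cite{Val86} computed them with $O(n\log^2n)$ gates, and the method of~\cite{BNT98} gives $O(n\log n)$. We improve this bound too.

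\begin{thm}\label{thm:pseudo}
For $0\leq T\leq n$ there is a monotone circuit of size $O(\varphi(n))$ that outputs $(\neg x_1,\ldots,\neg x_n)$ on every input $x$ with exactly $T$ ones.
\end{thm}

We do not determine the exact order of growth in either theorem.

\paragraph{Related work.}
Iwama, Morizumi and Tarui~\cite{IMT09} proved a lower bound of $8n-\log(n+1)-O(1)$ for inverters with the minimum number of negations, where $n+1$ is a power of two. Morizumi and Suzuki~\cite{MS10} built inverters of linear size with $(\log n)^{1+o(1)}$ negations.

With the minimum number of negations there is far less freedom. If $n+1$ is a power of two, then the negation gates must receive the binary digits of the number of ones~\cite{BNT98}. In particular, the first of them must be fed by a monotone circuit for majority. Comparator networks cannot provide such a circuit within our bound, since selecting the median needs $\Omega(n\log n)$ comparators~\cite{Ale69}. For earlier monotone circuits for thresholds see~\cite{HMP06,Ser21}.

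We borrow several known ideas. The backward pass through a network is from~\cite{BNT98}, and smoothing by expanders goes back to~\cite{AKS83}. The bids in Section~\ref{sec:block} resemble message passing for matchings~\cite{BSS08}. Hashing a sparse input to a small universe before using brute force is as in colour-coding~\cite{AYZ95}.

\paragraph{Structure.}
Section~\ref{sec:basic} fixes the notation and collects standard tools. Section~\ref{sec:main} derives both theorems from a statement about compressing strings while preserving their weight. Section~\ref{sec:reduction} reduces that statement to a circuit for a single block of inputs. Section~\ref{sec:selector} presents the main component of this circuit, and Section~\ref{sec:block} constructs it.

\section{Basic notions}\label{sec:basic}

Logarithms are binary. The \emph{weight} $|x|$ of a bit string is its number of ones, and strings are compared coordinatewise. We write $[P]$ for the truth value of $P$, and we put $t^+=\max(t,0)$ and $\clip(t,M)=\min(t^+,M)$. Intervals $[a,b]$ consist of integers.

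\subsection{Circuits}

Circuits use constants, negations, and binary gates $\land$ and $\lor$, with unrestricted fan-out. The \emph{size} is the number of gates. A circuit without negations is \emph{monotone}. A \emph{comparator} maps $(p,q)$ to $(p\land q,p\lor q)$. By~\cite{AKS83}, a network of $O(n\log n)$ comparators sorts $n$ bits.

\begin{fact}[\cite{BNT98}]\label{ft:reverse}
Given the inputs of a network of $S$ comparators and the negations of its outputs, a monotone circuit of size $O(S)$ computes the negations of its inputs. Consequently, Theorem~\ref{thm:pseudo} holds with size $O(n\log n)$.
\end{fact}

\begin{proof}
Process the comparators backwards, using $\neg p=\neg(p\lor q)\lor(q\land\neg(p\land q))$. On inputs of a fixed weight, the outputs of a sorting network are known constants.
\end{proof}

\subsection{Unary numbers}

A number $a\in[0,M]$, said to have \emph{range} $M$, is represented by the bits $[a\geq1],\ldots,[a\geq M]$. Monotone circuits perform the following operations.
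\begin{itemize}
\item A non-decreasing function of one number needs only rewiring.
\item The minimum or maximum of two numbers of range $M$ takes $O(M)$ gates. Hence $q$ such numbers are sorted with $O(Mq\log q)$ gates.
\item Numbers of total range $M$ are added with $O(M\log M)$ gates, by sorting their bits.
\item A number of range $\Lambda$, where $2\leq\Lambda\leq M$, is added to a number of range $M$ with $O(M\log\Lambda)$ gates. Indeed, $\Lambda$ consecutive bits of the sum are obtained by sorting the smaller number together with $2\Lambda$ consecutive bits of the larger one.
\end{itemize}

\subsection{Expanders and hypergraphs}

Let $\gamma_1,\ldots,\gamma_D$ be permutations of $[1,B]$, and let $b_1,\ldots,b_B\in[0,D^2]$. Split $b_j$ into \emph{shares}
\[b_{j,d}=\#\{t\in[1,b_j]: t\equiv d \pmod D\},\qquad d\in[1,D].\]
The \emph{load} of $v\in[1,B]$ is $\ell_v=\sum_d b_{\gamma_d(v),d}\in[0,D^2]$. Every share goes into exactly one load. Computing the loads takes $O(BD^2\log D)$ gates.

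\begin{lem}\label{lem:spread}
For every $0<\eta<1/2$ there is $D$ with $1/\eta\leq D\leq\eta^{-O(1)}$ and the following property. For every perfect square $B$ one can choose $\gamma_1,\ldots,\gamma_D$ so that, for all $b$, all but at most $\eta B$ loads are within $2\eta D^2$ of the mean $\mu$ of $b$.
\end{lem}

\begin{proof}
The Margulis--Gabber--Galil graph on $B$ vertices is given by eight permutations. Its normalised adjacency matrix $A$ has norm at most $5\sqrt2/8<0.89$ on the vectors with sum zero~\cite[Theorem~8.2]{HLW06}. Take the least $t$ with $0.89^t\leq\eta^{3/2}$, and let the $\gamma_d$ be the $D=8^t$ products of $t$ of these permutations. Then $\sum_v((A^tb)_v-\mu)^2\leq\eta^3BD^4$. So at most $\eta B$ indices satisfy $|(A^tb)_v-\mu|>\eta D^2$. Finally, $|\ell_v-(A^tb)_v|\leq D\leq\eta D^2$.
\end{proof}

The next lemma is the usual greedy construction of hypergraphs of large girth.

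\begin{lem}\label{lem:girth}
For $k\geq2$ there is a $4$-uniform hypergraph $H=(V,E)$ with $|V|\leq2^{O(k\log k)}$ and $|E|=k^7|V|$, in which every set of fewer than $k$ edges has an acyclic incidence graph.
\end{lem}

\begin{proof}
Put $B=k^7$ and $|V|=8(24B+1)^k$. Add edges one at a time, keeping all degrees at most $8B$. While $|E|<B|V|$, more than half of the vertices have degree below $8B$, and a ball of radius $k$ has at most $|V|/8$ vertices. So four vertices of degree below $8B$ are pairwise at distance more than $k$. They form the next edge, which closes no cycle of at most $k$ edges.
\end{proof}

\section{Inverters and pseudo-complements}\label{sec:main}

Our tool is a monotone circuit that shortens a string whose weight lies in a known window.

\begin{thm}\label{thm:window}
For all integers $n\geq2$, $T$ and $w\geq0$ there are an integer $c$ and a monotone circuit of size $O(\varphi(n))$, with $n$ inputs and at most $w+O(n/\log n)$ outputs, such that the output has weight $|x|-c$ whenever $T\leq|x|\leq T+w$.
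\end{thm}

In particular, $[|x|\geq T]$ can be computed with $O(\varphi(n))$ monotone gates. Apply the theorem to the window $[T-1,T]$, sort the outputs, and take the appropriate bit. The result is correct on the weights $T-1$ and $T$, and therefore everywhere, by monotonicity.

\subsection{Pseudo-complements}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
Put $N=\lceil\log n\rceil$. After padding with zeros, cut the input into $m$ groups of $N^2$ bits, so that $mN=O(n/\log n)$. Sort each group, obtaining numbers $a_1,\ldots,a_m$. Write $a_j=Nv_j+t_j$ with $0\leq t_j<N$. We first negate the bits of the quotients $v_j$, and then those of the remainders $t_j$.

The bits of $v_j$ are every $N$th bit of $a_j$. Let $v$ be the string of these $mN$ bits, and let $y$ consist of all the other bits of the $a_j$. Since $|v|+|y|=T$, we have $|y|\in[T-mN,T]$. Theorem~\ref{thm:window} turns $y$ into a string $u$ of length $O(n/\log n)$ and weight $|y|-c$. The string $vu$ has the fixed weight $T-c$, so Fact~\ref{ft:reverse} negates it with $O(n)$ gates.

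We can now compute the remainders with $O(n)$ gates. For $1\leq i<N$,
\[[t_j\geq i]=\bigvee_{0\leq d<N}\big([v_j<d+1]\land[a_j\geq dN+i]\big).\]
The number $mN-\sum_jt_j=N|v|+mN-T$ lies in $[0,mN]$ and is a non-decreasing function of $|v|$. So it is obtained by sorting $v$. Its bits and the bits of the $t_j$ form a string of length at most $2mN$ and of fixed weight $mN$. Fact~\ref{ft:reverse} negates this string with $O(n)$ gates.

For $0\leq i<N$ we have
\[[a_j<dN+i]=[v_j<d]\lor\big([v_j<d+1]\land[t_j<i]\big).\]
This gives the negations of all the bits of the $a_j$. A backward pass through the $m$ sorting networks yields the negated inputs, at cost $O(n\log\log n)$.
\end{proof}

\subsection{Inverters}

\begin{proof}[Proof of Theorem~\ref{thm:inverter}]
Let $\ell=\lceil\log(n+1)\rceil$, and let $b_{\ell-1}\cdots b_0$ be the binary expansion of $|x|$. For $i=\ell,\ldots,1$ we compute a string $u_i$ of weight $c_i+(|x|\bmod2^i)$, where $c_i$ is a constant. We start with $u_\ell=x$ and $c_\ell=0$.

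Given $u_i$, compute $b_{i-1}=[|u_i|\geq c_i+2^{i-1}]$ and negate it. Append $2^{i-1}$ copies of $\neg b_{i-1}$ to $u_i$. The new string has weight
\[c_i+2^{i-1}+(|x|\bmod2^{i-1}),\]
which lies in a known window of $2^{i-1}$ values. Let $u_{i-1}$ be its image under the circuit of Theorem~\ref{thm:window}.

If $u_i$ has length at most $2^{i+1}$, then $u_{i-1}$ has length at most $2^{i-1}+O(2^i/i)$. This is at most $2^i$ when $i$ exceeds an absolute constant. For the remaining values of $i$ we skip the compression, as the strings have bounded length. The total cost is $\sum_iO(\varphi(2^{i+2}))=O(\varphi(n))$, and we have used $\ell$ negations.

Finally, append to $x$ exactly $2^i$ copies of $\neg b_i$ for each $i<\ell$. The result has length at most $3n$ and the fixed weight $2^\ell-1$. Theorem~\ref{thm:pseudo} negates it.
\end{proof}

A \emph{slice function} equals $0$ on the weights below some $T$ and $1$ on the weights above $T$.

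\begin{cor}
Let a function $f$ of $n$ variables have a circuit of size $S$. Then $f$ has a circuit of size $2S+O(\varphi(n))$ with $\lceil\log(n+1)\rceil$ negations. If $f$ is a slice function, then it has a monotone circuit of size $2S+O(\varphi(n))$.
\end{cor}

\begin{proof}
By De Morgan's laws, $f(x)=g(x,\neg x)$ for a monotone circuit $g$ of size at most $2S$. The first claim follows from Theorem~\ref{thm:inverter}. For the second, let $\tilde x$ be the output of the circuit of Theorem~\ref{thm:pseudo}. Then $f(x)=(g(x,\tilde x)\land[|x|\geq T])\lor[|x|\geq T+1]$.
\end{proof}

\subsection{Overview of the proof of Theorem~\ref{thm:window}}

Smoothing reduces the theorem to inputs with few ones. These are processed in rounds. In each round the input is divided into blocks. A block with at most $\sqrt k$ occupied positions absorbs all its ones, while the other blocks pass some of theirs on. After $O(\log n/\log k)$ rounds nothing is left.

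With comparators, a round would cost $O(\log k)$ gates per bit, and we would gain nothing. We implement it with $O(\log\log k)$ gates per bit, for $k$ a small power of $\log n$. Most bits of a block are never counted directly. Instead, we compute a short monotone sketch of the block, such that a larger sketch implies a larger number of absorbed ones. This number is then recovered by brute force.

\section{Reduction to a single block}\label{sec:reduction}

The following proposition is proved in Section~\ref{sec:block}. Put $G=\lfloor(\log k)/20\rfloor$.

\begin{prop}\label{pro:block}
For every sufficiently large $k$ there are integers $P$ and $W$, with $2^{k^3}\leq P\leq2^{k^4}$ and $k\leq W\leq\sqrt P$, such that the following holds. For every $w\in[W,W^2]$ there are a decomposition $w=w'+w''$ with $w',w''\geq w/G$ and a monotone circuit of size $O(Pw\log\log k)$ that maps numbers $x_1,\ldots,x_P\in[0,w]$ to numbers
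\[r'_1,\ldots,r'_P\in[0,w'],\qquad r''_1,\ldots,r''_P\in[0,w''],\qquad o\in[0,kw]\]
so that:
\begin{enumerate}
\item $\sum_jx_j=o+\sum_j(r'_j+r''_j)$;
\item if at most $\sqrt k$ of the $x_j$ are non-zero, then all $r'_j$ and $r''_j$ are zero.
\end{enumerate}
\end{prop}

Between two rounds we change the partition into blocks.

\begin{lem}\label{lem:regroup}
Let $k\geq400$ and $P\geq k$. For every partition of $NP$ positions into $N$ blocks of size $P$ there is a second such partition with the following property. For every set $S$ of $s\leq N/P^2$ old blocks, at most $10s/\sqrt k$ new blocks have more than $\sqrt k$ positions in $\bigcup S$.
\end{lem}

\begin{proof}
Choose the new partition uniformly at random. Let $s\geq1$, $d=\lceil\sqrt k\rceil$ and $t=\lfloor10s/\sqrt k\rfloor+1$. Then $t\leq s$ and $dt>10s$. For fixed $S$ and fixed $t$ new blocks, the probability that these blocks have at least $dt$ positions in $\bigcup S$ is at most
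\[\binom{Pt}{dt}(s/N)^{dt}\leq(Ps/N)^{dt}\leq(s/N)^{5s}.\]
There are at most $\binom Ns^2\leq(N/s)^{4s}$ choices of $S$ and of the new blocks. So the probability of failure is at most $\sum_{s\geq1}P^{-2s}<1$.
\end{proof}

\begin{lem}\label{lem:sparse}
For every sufficiently large $n$ there are $\delta$ with $2^{-4\sqrt{\log n}}\leq\delta\leq1/\log n$ and a monotone circuit of size $O(\varphi(n))$, with $n$ inputs and $O(n/\log n)$ outputs, that preserves the weight of every input of weight at most $\delta n$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{pro:block} with $k=\lfloor(\log n)^{1/8}\rfloor$, and put $\delta=1/(W^2P^3)$. Pad the input with zeros to length $NPW^2\leq2n$. Distribute it among $NP$ positions, and sort the $W^2$ bits at each position. This costs $O(n\sqrt{\log n})$.

At the start of a round, each position holds a list of numbers. Their ranges are the same at all positions and add up to $W^2$. For each block and each index in the list we apply Proposition~\ref{pro:block}. The number $o$ goes to the output, and each position replaces $x_j$ by $r'_j$ and $r''_j$. The next round uses the partition given by Lemma~\ref{lem:regroup}.

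After every $r=\lfloor\log W/\log G\rfloor$ rounds we add up the list at each position. Thus the proposition is applied only with ranges in $[W,W^2]$. These additions cost $O(n\log W)=O(nr\log G)$ each time. So the amortised cost of a round is $O(n\log\log k)$.

Call a block \emph{heavy} if more than $\sqrt k$ of its positions hold a non-zero number. Initially there are at most $\delta n\leq N/P^2$ heavy blocks. After a round, non-zero numbers remain only in blocks that were heavy. By Lemma~\ref{lem:regroup}, the number of heavy blocks drops by a factor of at least $\sqrt k/10$ per round. After $O(\log n/\log k)$ rounds every position is empty, and the whole weight is in the output.

The size is $O(n\log\log k\cdot\log n/\log k)=O(\varphi(n))$. Each round produces at most $2nk/P$ output bits, which gives $O(n/\log n)$ in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
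We may assume that $n$ is large. Let $\delta$ be given by Lemma~\ref{lem:sparse} for length $2n$, and let $D=2^{O(\sqrt{\log n})}$ be given by Lemma~\ref{lem:spread} for $\eta=\delta$. Pad the input with zeros to length $BD^2\leq2n$, where $B$ is a perfect square. Sort groups of $D^2$ bits and compute the $B$ loads. This preserves the weight and costs $O(n\sqrt{\log n})$.

Call the bit $[\ell_v\geq i]$ \emph{low} if $i\leq T/B-2\delta D^2$, and \emph{high} if $i>(T+w)/B+2\delta D^2$. At most $w+4\delta BD^2+B=w+O(n/\log n)$ bits are neither low nor high. We output them unchanged.

If $T\leq|x|\leq T+w$, then Lemma~\ref{lem:spread} shows that at most $2\delta n$ high bits are $1$ and at most $2\delta n$ low bits are $0$. Pad the high bits with zeros to length $2n$ and apply Lemma~\ref{lem:sparse}. Pad the low bits with ones and apply the dual circuit, in which $\land,\lor$ and $0,1$ are exchanged. The dual circuit preserves the number of zeros, so it changes the weight by a constant.
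\end{proof}

\section{Selectors}\label{sec:selector}

A selector receives many numbers, each with a \emph{level}, and keeps track of the number whose level is highest. Along an increasing chain of inputs, the identity of that number may change many times. A selector accommodates $h$ levels at a cost of $O(\log h)$ gates per bit. In exchange, the selected number is protected only up to the increases of the others.

\begin{lem}\label{lem:selector}
For $h\geq3$ there are $q$ with $h^2\leq q\leq h^{O(1)}$ and a monotone circuit $\mathsf{sel}$ of size $O(q^2\log q)$, with $O(q^2/h)$ output bits, whose inputs are numbers $b_1,\ldots,b_q\in[0,q]$ and levels $\lambda_1,\ldots,\lambda_q\in[0,h]$, and which has the following property. Suppose that $\lambda_\sigma=\lambda'_\sigma=\lambda^*$, and that $\lambda_j,\lambda'_j<\lambda^*$ for all $j\neq\sigma$. If $\mathsf{sel}(b,\lambda)\leq\mathsf{sel}(b',\lambda')$, then
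\[b_\sigma-b'_\sigma\leq\sum_{j\neq\sigma}(b'_j-b_j)^+.\]
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:spread} with $\eta=1/h$ and $B=q=D^2$. Put $t=\lfloor q/h\rfloor$, $\tau=\lceil2q/h\rceil$ and $\Gamma=2\tau+1$. The circuit computes the loads $\ell_v$ and the \emph{boosted loads}
\[\hat\ell_v=\ell_v+\Gamma\cdot\max\Big(\max_j\lambda_j-1,\ \max_d\lambda_{\gamma_d(v)}\Big),\]
which have range $O(q)$. It outputs, in sorted order, the $D+t$ largest boosted loads and the $t+1$ smallest loads. The bounds on the size and on the number of outputs follow, since $D\leq q/h$.

Let $I$ be the set of the at most $D$ indices $v$ that receive a share of $b_\sigma$. In both inputs, the boost is $\Gamma\lambda^*$ on $I$ and $\Gamma(\lambda^*-1)$ outside $I$. Let $\mu$ be the mean of $b$, and put $\zeta=\lfloor\mu\rfloor-\tau$. For the first input, at most $t$ loads lie outside $[\zeta,\zeta+\Gamma]$. Consider
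\[\Psi=\sum_v(\hat\ell_v-\zeta-\Gamma\lambda^*)^+-\sum_v(\zeta-\ell_v)^+.\]

For the first input, the first sum has at most $D+t$ non-zero terms. By the comparison of the largest boosted loads, this sum is at least as large for the second input. For the first input the $(t+1)$st smallest load is at least $\zeta$, so the same holds for the second. Hence, for both inputs, the second sum involves only the $t$ smallest loads, and it is no larger for the second input. Therefore $\Psi(b)\leq\Psi(b')$.

With the boosts fixed, $\Psi$ is a sum of non-decreasing $1$-Lipschitz functions of the individual loads. For $v\in I$ this function is $\ell_v-\zeta$. So changing $b_\sigma$ changes $\Psi$ by exactly the same amount, while changing $b_j$ to $b'_j$ raises $\Psi$ by at most $(b'_j-b_j)^+$. This gives the inequality.
\end{proof}

\section{The circuit for a single block}\label{sec:block}

We now prove Proposition~\ref{pro:block}. Throughout, $k$ is sufficiently large.

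\subsection{Parameters}

Put $h=3\lceil\log k\rceil+3$ and $\Lambda=3h$. Take $q$ from Lemma~\ref{lem:selector}, $H=(V,E)$ from Lemma~\ref{lem:girth}, and a prime $K\in[k^6,2k^6]$. Define
\[U=16|E|+4kK,\qquad R=hU,\qquad W=k^2K|E|R.\]
Thus $W\leq2^{O(k\log k)}$. Given $w\in[W,W^2]$, let $C$ be the least multiple of $q$ with $(G+3)C\geq w$, and put
\[M=GC,\qquad w'=3C+4+R,\qquad w''=w-w'.\]
Then $C\geq kK|E|R$, $w/G\leq w'\leq w/2$, and $w''\leq M=O(w)$.

Take one copy of $H$ for each polynomial over $\F_K$ of degree less than $k^3$. The inputs $x_j$ are indexed by the edges $j$ of this disjoint union, so $P=K^{k^3}|E|$. The vertices are ordered copy by copy, in the same way within each copy. We also number the four vertices of each edge of $H$.

Cut the bits of $x_j$, starting from the lowest, into the following numbers.
\begin{center}
\begin{tabular}{l|cccccc}
number & $g_j$ & $c_j$ & $t_j$ & $u_j^0$ & $u_j^1$ & $a_j$\\\hline
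range & $C$ & $4$ & $R$ & $C$ & $C$ & $w''$
\end{tabular}
\end{center}
Each of them can be non-zero only if all the preceding ones are maximal. An edge is \emph{loaded} if $g_j=C$, and \emph{ready} if $t_j=R$. A vertex is \emph{active} if it is the $i$th vertex of an edge $j$ with $c_j\geq i$. A copy is active if it has an active vertex.

\subsection{Absorbing the low bits}

For each $i\in[1,w']$ we process the $P$ bits $[x_j\geq i]$ as follows. Keep $k$ bits, initially zero. Read the input in portions of at most $k$ bits. Sort each portion together with the kept bits, keep the $k$ largest, and emit the rest. This takes $O(P\log k)$ gates and emits $P$ bits. The kept bits contain all the ones, or $k$ of them if there are more.

The same monotone circuit is used for each $i$, and its input decreases with $i$. So the $j$th emitted bits form a number $r'_j\in[0,w']$.

Let $z\in[0,kC]$ be the number of kept ones for $i\leq C$, and let $z'$ be their number for $i>C$. The input is \emph{saturated} if $z=kC$. If it is not saturated, then the number $f$ of loaded edges satisfies
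\begin{equation}\label{eq:unsat}
f<k,\qquad fC\leq z,\qquad\text{and moreover}\qquad z'=\sum_j(c_j+t_j+u^0_j+u^1_j).
\end{equation}

\subsection{Bids}

For an edge $j$ and a vertex $s\in j$, put $\beta^0_{j,s}=0$ and
\[\pi^i_{j,s}=\max_{j'\ni s,\ j'\neq j}\beta^i_{j',s},\qquad
\beta^{i+1}_{j,s}=\min\Big(t_j,\ 3U+\med_{s'\in j\setminus\{s\}}\pi^i_{j,s'}\Big).\]
Here $\med$ is the median of three numbers, and an empty maximum is $0$. We call $\beta_{j,s}=\beta^k_{j,s}$ the \emph{bid} and $\pi_{j,s}=\pi^k_{j,s}$ the \emph{price}. Both lie in $[0,R]$. The edge $j$ \emph{wins} $s$ if $\beta_{j,s}\geq\pi_{j,s}+U$. A vertex is won by at most one edge.

\begin{lem}\label{lem:bids}
Bids and prices are non-decreasing functions of the $t_j$. Moreover:
\begin{enumerate}
\item If every $t_j$ grows by at most $d$, then so does every bid and every price.
\item If a single $t_j$ grows from $v-1$ to $v$, then every price that changes takes a new value congruent to $v$ modulo $U$.
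\item If the input is not saturated, then a ready edge wins its two cheapest vertices, with ties broken arbitrarily. It also wins each of its vertices whose price exceeds its cheapest price by less than $2U$.
\end{enumerate}
\end{lem}

\begin{proof}
Bids and prices are built from the $t_j$ and $0$ by minima, maxima and adding $3U$. This gives monotonicity and item~1. It also shows that $[\pi_{j,s}\geq y]$ depends only on bits $[t_{j'}\geq y']$ with $y'\equiv y\pmod U$, which gives item~2.

For item~3, the edges with $t_j>0$ are fewer than $k$, so they form a forest. All other edges bid $0$. The \emph{branch} of $(j,s)$ consists of the edges of the forest that are reachable from $j$ without passing through $s$. By induction, if the branch has $e$ edges, then $\beta^i_{j,s}$ is constant for $i\geq e$. So the bids are a fixed point of the recursion.

If $\beta_{j,s}>3U(i+1)$, then two disjoint sub-branches have bids above $3Ui$. By induction, a bid above $3Ui$ needs a branch with at least $2^{i+1}-1$ edges. Hence all bids are at most $3U\lceil\log k\rceil=R-3U$. For a ready edge we get
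\[\beta_{j,s}=3U+\med_{s'\in j\setminus\{s\}}\pi_{j,s'}.\]
This median is at least the cheapest price of $j$. If $s$ is one of the two cheapest vertices, then the median is at least $\pi_{j,s}$. Both assertions follow.
\end{proof}

\subsection{Passing on the high bits}

We next define how much of $a_j$ is passed on. The definition is arranged so that raising one input bit pushes at most one other bit out of the block.

Give the pairs $(j,s)$ with $s\in j$ in $H$ distinct \emph{offsets} $d_{j,s}\in[0,4|E|-1]$, and use the same offsets in all copies. Define the \emph{rounded prices} and the \emph{preferences}
\[p_{j,s}=\lfloor(\pi_{j,s}+d_{j,s})/U\rfloor\in[0,h],\qquad
\kappa_{j,s}=\sum_{s'\in j\setminus\{s\}}p_{j,s'}\in[0,\Lambda].\]
The \emph{rank} $\rho_s$ is the number of active vertices before $s$, capped at $4k$.

Define $M+\Lambda$ \emph{steps} by $\tau_1=2\lceil\sqrt k\rceil C$ and $\tau_{i+1}=\tau_i+\lceil4\tau_i/C\rceil$. Let $F(v)$ be the number of steps that are at most $v$. Since $\tau_{i+1}\leq(1+5/C)\tau_i$ and $M+\Lambda\leq(G+1)C$, we have
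\begin{equation}\label{eq:last}
\tau_{M+\Lambda}\leq\tau_1e^{5(G+1)}\leq kC-k.
\end{equation}
Steps above $z$ are at least $4z/C$ apart, so
\begin{equation}\label{eq:one-step}
F(v+m)-F(v)\leq1\qquad\text{whenever }v\geq z\text{ and }0\leq m\leq4z/C.
\end{equation}
If the input is not saturated, then by~\eqref{eq:unsat} it has at most $4f\leq4z/C$ active vertices. So the values $F(z+\rho_s)$ at active vertices all lie in $\{F(z),F(z)+1\}$.

Now put
\[\theta_j=\clip\Big(\max_{s\in j}\big(F(z+\rho_s)+\kappa_{j,s}\big)-\Lambda,\ M\Big),\qquad r''_j=\min(a_j,\theta_j),\]
\[A=\sum_j(a_j-\theta_j)^+,\qquad o=z+z'+A.\]
Item~1 of Proposition~\ref{pro:block} holds by these definitions. If at most $\sqrt k$ inputs are non-zero, then all low bits are kept, and $z+\rho_s<\tau_1$ for every $s$. Then every $\theta_j$ is $0$, which gives item~2. For a saturated input, \eqref{eq:last} gives $\theta_j=M$ for all $j$, so $A=0$. In all cases $o\leq kw$.

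It remains to compute $o$ by a small monotone circuit.

\subsection{The sketch}

For $i\in[0,G-1]$ define the \emph{chunks} $a^i_j=\clip(a_j-iC,C)$ and $\theta^i_j=\clip(\theta_j-iC,C)$. Put
\[y^i_j=\min(u_j^{i\bmod2},\theta^i_j),\qquad b^i_j=\max(a^i_j,y^i_j).\]
Since $a_j>0$ implies $u^0_j=u^1_j=C$, we have
\begin{equation}\label{eq:chunks}
A=\sum_iA^i,\qquad\text{where}\qquad A^i=\sum_j(a^i_j-\theta^i_j)^+=\sum_jb^i_j-\sum_jy^i_j.
\end{equation}
For $\varepsilon\in\{0,1\}$, define the \emph{level} $\lambda^\varepsilon_{j,s}=\lfloor(\beta_{j,s}+\varepsilon U/2)/U\rfloor\in[0,h]$.

Split the edges at each vertex into groups of $q$, in the same way in all copies. Pad the last group with dummy edges of value and level zero. Cut each $b^i_j$ into $C/q$ consecutive segments of range $q$. For each vertex $s$, group at $s$, value of $\varepsilon$, chunk and segment, apply a selector to the $q$ corresponding segments, with the levels $\lambda^\varepsilon_{j,s}$.

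The \emph{local sketch} of a copy consists of the following.
\begin{enumerate}
\item[(S1)] For each edge $j$, the numbers $c_j$, $t_j$ and $\lfloor(u^0_j+u^1_j+a_j)/K\rfloor$.
\item[(S2)] For each vertex $s$, the number $\rho_s$ if $s$ is active, and $0$ otherwise.
\item[(S3)] For each vertex $s$, each $\varepsilon,e\in\{0,1\}$ and each $\lambda\in[1,h]$, the maximum of $u^e_j$ over the edges $j\ni s$ with $\lambda^\varepsilon_{j,s}\geq\lambda$.
\item[(S4)] For each vertex $s$, each $\varepsilon$, each $\lambda\in[1,h]$, and each chunk and segment, the bitwise disjunction of the selector outputs over the groups at $s$ that contain an edge with $\lambda^\varepsilon_{j,s}\geq\lambda$.
\end{enumerate}
The local sketch of an inactive copy is zero.

For $\alpha\in\F_K$, put the copy indexed by a polynomial $p$ into the \emph{bucket} $p(\alpha)$. The \emph{sketch} $\sk_\alpha(x)$ consists of $z$, $z'$ and, for each bucket, the bitwise disjunction of the local sketches in that bucket. Call $\alpha$ \emph{good} for $x$ if $x$ is not saturated and its active copies lie in distinct buckets. An unsaturated input has fewer than $k$ active copies, and two polynomials agree at fewer than $k^3$ points. So more than half of all $\alpha$ are good for it.

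\begin{lem}\label{lem:key}
Suppose that $\alpha$ is good for $x$, and that either $\alpha$ is good for $\tilde x$ or $\tilde x$ is saturated. If $\sk_\alpha(x)\leq\sk_\alpha(\tilde x)$, then $o(x)\leq o(\tilde x)$.
\end{lem}

\subsection{Proof of Lemma~\ref{lem:key}}

\paragraph{The case when $\tilde x$ is saturated.}
Here $o(\tilde x)=kC+z'(\tilde x)\geq kC+z'(x)$. So it is enough to show that $z+A\leq kC$ for the input $x$. Let $m=M+\Lambda-F(z)$ be the number of steps above $z$. We have $\theta_j\geq M-m$ for all $j$, and so $A\leq fm$. If $m=0$ we are done. Otherwise these $m$ steps are at least $f$ apart, and~\eqref{eq:last} gives $z+fm\leq\tau_{M+\Lambda}+f\leq kC$.

\medskip
From now on $\alpha$ is good for both inputs. We identify each active copy with its bucket, and we regard an empty bucket as a copy in which all numbers are zero. Thus $x$ and $\tilde x$ are compared on the same $K$ copies of $H$. The value $z$ and the ranks remain those of the original inputs. We write $\Delta$ for the value at $\tilde x$ minus the value at $x$.

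By the comparison of the sketches, $\Delta z$, $\Delta c_j$ and $\Delta t_j$ are non-negative. Every vertex $s$ active in $x$ is active in $\tilde x$, and it satisfies $\Delta\rho_s\geq0$. Let $J\subseteq\tilde J$ be the sets of ready edges of $x$ and of $\tilde x$. By~\eqref{eq:unsat},
\begin{equation}\label{eq:delta-o}
\Delta o=\Delta z+\sum_j\big(\Delta c_j+\Delta t_j+\Delta u^0_j+\Delta u^1_j\big)+\Delta A.
\end{equation}
Let $Z\leq\sum_j\Delta t_j$ be the number of pairs $(j,v)$ such that $t_j(x)<v\leq t_j(\tilde x)$ and $-v$ is congruent modulo $U$ to an offset.

\begin{claim}\label{cl:push}
We have $\Delta\theta_j\geq0$ for $j\in J$, and $\sum_{j\in J}\Delta\theta_j\leq\Delta z+\sum_j\Delta c_j+Z$.
\end{claim}

\begin{proof}
All the vertices of an edge in $J$ are active in $x$, so the first assertion follows by monotonicity.

First keep $z$ and the ranks as in $x$, and raise the $t_j$ one unit at a time. By Lemma~\ref{lem:bids}, when $t_j$ reaches $v$, a rounded price $p_{j',s}$ can change only if $j'$ is in the copy of $j$ and $v+d_{j',s}\equiv0\pmod U$. So at most one rounded price changes, and it changes by one. Altogether $\sum_{j\in J}\theta_j$ grows by at most $Z$.

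Now keep the preferences of $\tilde x$, and change $z$ and the ranks. Both before and after this change, the values $F(z+\rho_s)$ at the vertices of $j\in J$ differ by at most one. So the maximum defining $\theta_j$ is attained at a vertex of largest preference, that is, of smallest rounded price. The price of such a vertex exceeds the cheapest price of $j$ by less than $2U$. By Lemma~\ref{lem:bids}, it is won by $j$ in $\tilde x$. No vertex is won twice. Hence $\sum_{j\in J}\theta_j$ grows by at most the sum of $\Delta F(z+\rho_s)$ over the vertices $s$ active in $x$.

Let $x$ have $m$ active vertices and $\tilde x$ have $m+e$, so that $e\leq\sum_j\Delta c_j$. The ranks of these $m$ vertices are $0,\ldots,m-1$ in $x$. In $\tilde x$ they are distinct and less than $m+e$. So the last sum is at most
\[\sum_{i<m}\big(F(z(\tilde x)+e+i)-F(z(x)+i)\big)=\sum_{v=z(x)}^{z(\tilde x)+e-1}\big(F(v+m)-F(v)\big).\]
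By~\eqref{eq:one-step}, this is at most $\Delta z+e$.
\end{proof}

\paragraph{The case when $\Delta t_j>U/4$ for some $j$.}
Among $U/4$ consecutive values of $v$, at most $4|E|$ are counted in $Z$. Therefore
\[\sum_j\Delta t_j-Z\geq U/4-4|E|=kK.\]
Put $\psi_j=u^0_j+u^1_j+(a_j-\theta_j)^+$. This is a non-decreasing $1$-Lipschitz function of $u^0_j+u^1_j+a_j$, and it is $1$-Lipschitz in $\theta_j$. By~(S1), $\Delta\psi_j\geq-K-\Delta\theta_j$ for $j\in J$. For $j\notin J$ we have $\psi_j(x)=0$. Since $|J|<k$, Claim~\ref{cl:push} and~\eqref{eq:delta-o} give $\Delta o\geq0$.

\paragraph{The case when $\Delta t_j\leq U/4$ for all $j$.}
In this case both inputs select the same edges.

\begin{claim}\label{cl:dominate}
We have $\Delta u^e_j\geq0$ for all $j$ and $e$, and $\sum_j\Delta b^i_j\geq0$ for every chunk $i$.
\end{claim}

\begin{proof}
Outside $\tilde J$, the numbers $u^e_j$ and $b^i_j$ vanish in both inputs. Let $j\in\tilde J$ win $s$ in $\tilde x$. Choose $\varepsilon$ so that $\beta_{j,s}(\tilde x)+\varepsilon U/2$ has remainder at least $U/2$ modulo $U$. By Lemma~\ref{lem:bids}, $0\leq\Delta\beta_{j,s}\leq U/4$. So $\lambda^\varepsilon_{j,s}$ has the same value $\lambda\geq1$ in both inputs. In both inputs every other bid at $s$ is at most $\beta_{j,s}(\tilde x)-U$, so its level is less than $\lambda$.

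For these $s$, $\varepsilon$ and $\lambda$, in both inputs, (S3) is $u^e_j$ and (S4) consists of the selector outputs of the group of $j$. Thus $\Delta u^e_j\geq0$. Apply Lemma~\ref{lem:selector} to each segment and add up the results. The segments of a number cannot change in opposite directions, so we obtain
\begin{equation}\label{eq:charge}
(-\Delta b^i_j)^+\leq\sum_{j'\ni s,\ j'\neq j}(\Delta b^i_{j'})^+.
\end{equation}

Let each $j\in\tilde J$ reserve its two cheapest vertices in $\tilde x$. It wins them, so no vertex is reserved twice. Add up~\eqref{eq:charge} over all reservations. Each edge of $\tilde J$ appears twice on the left. It appears at most twice on the right, since only two of its four vertices can be reserved by other edges. Hence $\sum_j(-\Delta b^i_j)^+\leq\sum_j(\Delta b^i_j)^+$.
\end{proof}

The values $\theta_j(\tilde x)$ for $j\in\tilde J$ differ by at most $\Lambda+1\leq C$. So there is $i_0$ such that, for all $j\in\tilde J$, we have $\theta^i_j(\tilde x)=C$ when $i<i_0$ and $\theta^i_j(\tilde x)=0$ when $i>i_0+1$. We bound $-\Delta A^i$ for each chunk.
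\begin{itemize}
\item If $i<i_0$, then $-\Delta A^i\leq A^i(x)\leq\sum_{j\in J}(C-\theta^i_j(x))=\sum_{j\in J}\Delta\theta^i_j$.
\item If $i\in\{i_0,i_0+1\}$, then by~\eqref{eq:chunks} and Claim~\ref{cl:dominate},
\[-\Delta A^i\leq\sum_j\Delta y^i_j\leq\sum_j\Delta u_j^{i\bmod2}+\sum_{j\in J}\Delta\theta^i_j.\]
For the second inequality, change $\theta^i_j$ first and $u^{i\bmod 2}_j$ afterwards. The first change has no effect when $j\notin J$, because then $u^{i\bmod2}_j(x)=0$.
\item If $i>i_0+1$, then every $y^i_j(\tilde x)$ is zero, and so $-\Delta A^i\leq\sum_j\Delta y^i_j\leq0$.
\end{itemize}
The two middle chunks have different parities. Summing over $i$ gives
\[-\Delta A\leq\sum_j(\Delta u^0_j+\Delta u^1_j)+\sum_{j\in J}\Delta\theta_j.\]
Claim~\ref{cl:push} and~\eqref{eq:delta-o} now give $\Delta o\geq0$. This completes the proof of Lemma~\ref{lem:key}.\qed

\subsection{Decoding the sketch}

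For $\alpha\in\F_K$, let $o_\alpha(\tilde x)$ be the maximum of $o(x)$ over the inputs $x$ such that $\alpha$ is good for $x$ and $\sk_\alpha(x)\leq\sk_\alpha(\tilde x)$. By Lemma~\ref{lem:key}, $o_\alpha(\tilde x)=o(\tilde x)$ if $\alpha$ is good for $\tilde x$. If $\tilde x$ is saturated, then $o_\alpha(\tilde x)\leq o(\tilde x)=z+z'$ for every $\alpha$. Therefore, on every input,
\[o=\max\big(z+z',\ \text{the median of the }K\text{ numbers }o_\alpha\big).\]

Each bit of $o_\alpha$ is a monotone disjunctive normal form in the bits of $\sk_\alpha$. It has at most one term for each vector $\sk_\alpha(x)$ with $\alpha$ good for $x$. Such a vector is determined by:
\begin{itemize}
\item the numbers $z$ and $z'$;
\item the bucket, the edge of $H$ and the value $x_j$ of each of the fewer than $k$ edges with $c_j>0$;
\item the relative order of the active copies.
\end{itemize}
So there are at most $2^{O(k^2\log k)}$ terms. The sketch has length $2^{O(k\log k)}$. The whole decoder therefore has size $2^{O(k^2\log k)}\leq P$.

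\subsection{The size of the circuit}

Absorbing the low bits costs $O(w'P\log k)=O(Pw)$, since $w'=O(w/\log k)$. Adding up $z$ and $z'$ costs $O(kw\log(kw))=O(Pw)$. The remaining costs, per copy of $H$, are as follows.
\begin{itemize}
\item Bids, prices, preferences and levels cost $O(k|E|^2R)=O(|E|w)$.
\item The active vertices are found with $O(|E|)$ gates. A running count gives the ranks with $O(k)$ gates per vertex. Each bit of $F(z+\rho_s)$ has the form
\[\bigvee_{r=0}^{4k}\big([\rho_s\geq r]\land[z\geq\tau_i-r]\big).\]
The total is $O(|E|+|V|kM)=O(|E|w)$.
\item The numbers $\theta_j$, $r''_j$ and $b^i_j$ cost $O(|E|M\log\Lambda)=O(|E|w\log\log k)$.
\item There are at most $4|E|/q+|V|\leq5|E|/q$ groups, with $2M/q$ selectors each. They cost $O(|E|M\log q)=O(|E|w\log\log k)$.
\item Part (S3) costs $O(|E|hC)=O(|E|w)$. Part (S4) costs $O(h\cdot(M/q)\cdot q^2/h)=O(qM)$ per group, hence $O(|E|w)$.
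\item A local sketch has length
\[O\big(|E|(R+w/K)+|V|(k+hC+qM)\big)=O(|E|w/K).\]
So adding it to its bucket, for all $K$ values of $\alpha$, costs $O(|E|w)$.
\end{itemize}
There are $P/|E|$ copies, so the total size is $O(Pw\log\log k)$. This proves Proposition~\ref{pro:block}, and with it Theorems~\ref{thm:window}, \ref{thm:pseudo} and~\ref{thm:inverter}.\qed

\section{Conclusions}

Problem~\ref{prob:main} has a negative answer. Reducing the number of negations to Markov's bound costs $o(n\log n)$ additional gates, and so does removing all the negations from a circuit for a slice function.

\subsection{Limitations}

The saving over $n\log n$ is a factor of order $\log\log n/\log\log\log n$, and the constants are very large. The partitions of Lemma~\ref{lem:regroup} are chosen at random, so the circuits are not explicit. We also do not retain the logarithmic depth achieved in~\cite{BNT98}.

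\subsection{Further work}

The bottleneck is the decoder. It forces the block size to be exponential in a power of $k$, and so $k$ can only be polylogarithmic in $n$. A version of Proposition~\ref{pro:block} with much smaller blocks would allow fewer rounds.

\begin{prob}
What is the order of growth of the smallest inverter with $\lceil\log(n+1)\rceil$ negations? Can size $o(n\log n)$ be combined with depth $O(\log n)$?
\end{prob}

\end{document}
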